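\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\eps{\epsilon}
\def\di{\mathrm{d}}

\begin{document}

\title{Fluctuation bounds for one-dimensional\\
random walk in dynamic random environment:\\
simple symmetric exclusion at the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A nearest-neighbor random walk on $\Z$ is pushed to the right by the particles, and to the left by the holes, of a simple symmetric exclusion process in equilibrium. At density $\tfrac12$ the walk has zero speed and keeps meeting the same particles. The size of its fluctuations is an open problem, with no polynomial bound available on either side.

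We prove that, for all values of the jump rates, the fluctuations at time $t$ are at least $\sqrt t/(\log t)^\kappa$. Up to the logarithmic factor this is the predicted order. It rules out the subdiffusive phase suggested by simulations, however slow the environment is. We also prove that the fluctuations are at most $t^{0.99}$, and that the speed is H\"older continuous at the critical density. The exponents in the last two results are not expected to be sharp.
\end{abstract}

\section{Introduction and main results}
\label{S1}

\subsection{Random walk on the simple symmetric exclusion process}
\label{S1.1}

The environment $\xi=(\xi_t)_{t\ge0}$ is the simple symmetric exclusion process on $\{0,1\}^\Z$. Its generator acts on cylinder functions as
\begin{equation}
(\cL f)(\eta)=\sum_{x\in\Z}\big[f(\eta^{x,x+1})-f(\eta)\big],
\end{equation}
where $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ swapped. We draw $\xi_0$ from the Bernoulli product measure $\nu_\rho$, $\rho\in(0,1)$, so that $\xi$ is stationary.

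Fix $0\le\beta<\alpha<\infty$. Given $\xi$, the walk $X=(X_t)_{t\ge0}$ starts from $0$ and jumps
\begin{equation}\label{rates}
\begin{aligned}
&x\to x+1\quad\text{at rate}\quad \beta+(\alpha-\beta)\,\xi_t(x),\\
&x\to x-1\quad\text{at rate}\quad \alpha-(\alpha-\beta)\,\xi_t(x).
\end{aligned}
\end{equation}
This is the model of Avena, den Hollander and Redig \cite{AHR}. Since $\alpha$ and $\beta$ are arbitrary, a change of time scale covers every positive exclusion rate. We write $\P_\rho$ for the \emph{annealed} law, abbreviate $\P=\P_{1/2}$, and put
\begin{equation}
M_t=\max_{0\le s\le t}|X_s|.
\end{equation}
The law of $-X$ under $\P_\rho$ is that of $X$ under $\P_{1-\rho}$. In particular, $X$ is symmetric at the \emph{critical density} $\rho=\tfrac12$.

\subsection{Fluctuation bounds}
\label{S1.2}

Our main result says that the fluctuation exponent at the critical density is at least $\tfrac12$.

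\begin{theorem}\label{lower} {\bf [Lower bound]}
There is a universal constant $\kappa<\infty$ such that, for all $0\le\beta<\alpha<\infty$:\\
(a) For all large $t$,
\begin{equation}
\P\Big(X_t\ge\frac{\sqrt t}{(\log t)^\kappa}\Big)
=\P\Big(X_t\le-\frac{\sqrt t}{(\log t)^\kappa}\Big)\ge10^{-4}.
\end{equation}
(b) $\P$-a.s., $M_t\ge\sqrt t/(\log t)^\kappa$ for all large $t$.
\end{theorem}

In the other direction, the exponent is bounded away from $1$, uniformly in the parameters.

\begin{theorem}\label{upper} {\bf [Upper bound]}
For all $0\le\beta<\alpha<\infty$ there are $c,C\in(0,\infty)$ such that
\begin{equation}
\P\big(M_t\ge t^{0.99}\big)\le Ce^{-c(\log t)^2},\qquad t\ge2.
\end{equation}
Moreover, $\P$-a.s., $M_t\le t^{0.99}$ for all large $t$.
\end{theorem}

\begin{theorem}\label{speed} {\bf [H\"older continuity of the speed]}
For all $0\le\beta<\alpha<\infty$ there is a $C<\infty$ such that, for all $\rho\in(0,1)$,
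\begin{equation}
\limsup_{t\to\infty}t^{-1}|X_t|\le C\,|\rho-\tfrac12|^{0.01}\qquad\P_\rho\text{-a.s.}
\end{equation}
\end{theorem}

Section~\ref{S2} collects correlation and decoupling inequalities. Theorem~\ref{lower} is proved in Section~\ref{S3}, and Theorems~\ref{upper}--\ref{speed} in Section~\ref{S4}.

\subsection{Discussion}
\label{S1.3}

{\bf Literature.}
In \cite{AHR} it is shown that the exclusion process creates traps that hold the walk near the origin at subexponential cost. This raised the question whether such traps also affect the typical behavior, as they do in a static environment. There, at $\rho=\tfrac12$ and for $\beta>0$, the displacement is only of order $(\log t)^2$ \cite{Si}.

Away from zero speed the question has been answered. Limit theorems were first proved under a strong drift condition \cite{ASV} and for very fast or very slow exclusion \cite{HS}; see \cite{JM} for a rescaled model. For the discrete-time version of (\ref{rates}), Hil\'ario, Kious and Teixeira \cite{HKT} proved a law of large numbers at all but at most two densities, an invariance principle when the speed is non-zero, and $X_t=o(t)$ at $\rho=\tfrac12$. Conchon-Kerjan, Kious and Rodriguez \cite{CKR} proved that the speed is strictly increasing in $\rho$, so that it vanishes only at $\rho=\tfrac12$.

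The critical density is different, because the walk does not outrun the environment and the renewal structure is lost. Upper and lower bounds on the critical fluctuations, and H\"older continuity of the speed at the critical density, are listed as open problems in \cite[Section 1.2]{CKR}. The predictions disagree. The simulations in \cite{AT} suggest an exponent that depends on the parameters and can lie below or above $\tfrac12$. The self-consistent approximation in \cite{Go} gives $\tfrac23$ at weak coupling. In \cite{BP,Hu} it is argued that the exponent is always $\tfrac12$, possibly with logarithmic corrections. Theorem~\ref{lower} proves the lower half of this last prediction.

The closest rigorous result that we know of is due to Baldasso, Hil\'ario, Kious and Teixeira \cite{BHKT}. They obtain a lower bound $t^a$, for some $a>0$, for symmetric walks that are weakly coupled to a positively associated environment with sufficiently fast polynomial mixing. The exclusion process does not meet their assumptions. They also ask, in their setting, for an upper bound of the type in Theorem~\ref{upper}.

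\medskip\noindent
{\bf Lower bound.}
If the walk moves much less than $\sqrt t$ in time $t$, then the environment forgets a shift by $X_t$ in a time much shorter than $t$. The next increment of the walk can therefore be read off at the origin instead of at $X_t$. Increments read off at deterministic locations are positively correlated. Hence a truncated second moment of $X_t$ nearly doubles when $t$ doubles, and the walk cannot fall further below the diffusive scale. The argument needs no information on the environment as seen from the walk. It does need a bound on $M_t$ in terms of $X_t$, and a bound on the motion of the walk while the shift is being forgotten. These are Lemmas~\ref{maximal} and \ref{gap}.

The use of positive correlations to get supermultiplicativity, and the count of the exclusion paths that visit an interval, follow \cite[Lemmas 2.1 and 4.1]{AHR}. Lemma~\ref{lateral} is a version of the lateral decoupling of \cite{HKT}. Fourier--Walsh expansions were used to study decorrelation under exclusion dynamics in \cite{BGS}.

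\medskip\noindent
{\bf Upper bound.}
Strips that are much further than $\sqrt t$ apart are nearly independent up to time $t$. By symmetry, a walk started in the middle of a strip leaves it on the right with probability at most $\tfrac12$, and otherwise it delays every walk behind it. This lowers the speed by a constant factor on each scale. The idea of delaying a walk by slower walks ahead of it comes from \cite{BHT}.

\medskip\noindent
{\bf What remains open.}
We do not prove the matching upper bound $t^{1/2+o(1)}$, nor the quadratic behavior of the speed predicted in \cite{Hu}. We also do not know whether the logarithm in Theorem~\ref{lower} can be removed. All three proofs use the symmetry of (\ref{rates}).

\section{Graphical representation and decoupling}
\label{S2}

In Section~\ref{S2.1} we couple the walks started from all space-time points. In Section~\ref{S2.2} we prove three decoupling lemmas.

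Constants $c,C\in(0,\infty)$ may change from line to line. They depend at most on $\alpha$ and $\beta$, and are called \emph{universal} if they depend on neither. The symbol $\Lambda(t)$ stands for $Ce^{-c(\log t)^2}$ with such constants.

\subsection{The flow and its correlations}
\label{S2.1}

Let $\omega$ consist of three independent ingredients:
\begin{itemize}
\item[(1)] \emph{Spins} $\eta\in\{0,1\}^\Z$ with law $\nu_\rho$.
\item[(2)] \emph{Links}, placed on each edge at Poisson rate $1$. The collection of links is denoted by $\pi$.
\item[(3)] \emph{Right arrows} and \emph{left arrows}, each placed at each site at Poisson rate $\alpha$. Each arrow is independently declared \emph{strong} with probability $\beta/\alpha$.
\end{itemize}
The \emph{label} $y\in\Z$ starts from $y$ at time $0$ and crosses every link it meets. It moves like $y+Z$, where $Z$ is the simple random walk that jumps at rate $1$ in each direction. At any time each site carries exactly one label. Put $\xi_t(x)=\eta(y)$, with $y$ the label at $x$ at time $t$.

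A right arrow at $(x,t)$ is \emph{active} if it is strong or $\xi_t(x)=1$. A left arrow at $(x,t)$ is active if it is strong or $\xi_t(x)=0$. Let $\Phi_{s,t}(x)$ be the position at time $t$ of the walk that starts from $x$ at time $s$ and follows the active arrows. Then $X_t=\Phi_{0,t}(0)$ has law $\P_\rho$. Walks coalesce when they meet, so
\begin{equation}\label{flow}
\Phi_{s,u}=\Phi_{t,u}\circ\Phi_{s,t}\quad(s\le t\le u),\qquad
x\mapsto\Phi_{s,t}(x)\text{ is non-decreasing}.
\end{equation}
The law of the \emph{flow} $\Phi$ is invariant under space-time shifts. For $\rho=\tfrac12$ it is also invariant under $\Phi_{s,t}(x)\mapsto-\Phi_{s,t}(-x)$.

A random variable is a function of the flow \emph{during} a time interval $I$ if it depends only on $\{\Phi_{s,t}(x)\colon s,t\in I,\,x\in\Z\}$. It is \emph{increasing} if it is non-decreasing in these variables. Write $\P^\pi$ and $\E^\pi$ for probability and expectation given the links.

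\begin{lemma}\label{fkg}
(a) If $F,G$ are bounded and increasing, then $\E^\pi(FG)\ge\E^\pi(F)\,\E^\pi(G)$.\\
(b) If $F$ is a bounded function of the flow during $[s,t]$, then $\E^\pi(F)$ depends only on the links in $(s,t]$.\\
(c) If $F_1,\dots,F_n$ are bounded, non-negative, increasing functions of the flow during intervals with disjoint interiors, then $\E(\prod_iF_i)\ge\prod_i\E(F_i)$.
\end{lemma}

\begin{proof}
Given $\pi$, the flow is non-decreasing in the spins and the right arrows, and non-increasing in the left arrows. So (a) is the Harris--FKG inequality for independent Bernoulli variables and Poisson processes (see \cite[Theorem 20.4]{LP}). Given $\pi$, the configuration $\xi_s$ is a permutation of $\eta$, so it has the same law as $\eta$ and is independent of the arrows. This gives (b). Finally, $\E^\pi(\prod_iF_i)\ge\prod_i\E^\pi(F_i)$ by (a), and the factors on the right are independent by (b).
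\end{proof}

Define
\begin{equation}
p(t,x)=\P(X_t\ge x),\qquad t,x\in[0,\infty).
\end{equation}
If $X_s\ge\lceil x\rceil$ and $\Phi_{s,s+t}(\lceil x\rceil)\ge\lceil x\rceil+y$, then $X_{s+t}\ge x+y$. Moreover, $p(t,0)\ge\tfrac12$ by symmetry. Hence Lemma~\ref{fkg}(c) gives
\begin{equation}\label{super}
p(s+t,x+y)\ge p(s,x)\,p(t,y),\qquad p(s+t,x)\ge\tfrac12\,p(s,x).
\end{equation}
In particular,
\begin{equation}\label{pstar}
p(t,1)\ge p_*:=\tfrac12\,p(1,1)>0,\qquad t\ge1.
\end{equation}

\subsection{Three decoupling lemmas}
\label{S2.2}

Let $t\ge2$, $b=\sqrt t\log t$ and $x\in\Z$. Then
\begin{equation}\label{labels}
\P\big(\text{during $[0,t]$ some label visits both $x$ and a site at distance $\ge b/4$ from $x$}\big)\le\Lambda(t).
\end{equation}
Indeed, such a label $y$ must move at least $\max\{|y-x|,b/8\}$ from its starting point. It remains to sum over $y$ the standard bound $P(\max_{s\le t}|Z_s|\ge r)\le2\exp[-c\min\{r^2/t,r\}]$.

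The first lemma decouples distant strips. It holds for every $\rho$.

\begin{lemma}\label{lateral}
Let $t\ge2$, and let $J_1,\dots,J_n\subset\Z$ be finite intervals at mutual distances at least $\sqrt t\log t$. On an extended probability space there are mutually independent copies $\omega^1,\dots,\omega^n$ of $\omega$ with the following property. Outside an event of probability at most $n\Lambda(t)$, for every $i$ the active arrows of $\omega$ and $\omega^i$ agree on $J_i\times[0,t]$.
\end{lemma}

\begin{proof}
We may assume that $b=\sqrt t\log t\ge4$. Let $J_i^+$ be the set of sites at distance less than $b/2$ from $J_i$. These sets are disjoint. Let $\omega^i$ use the spins, arrows and links of $\omega$ inside $J_i^+$, and fresh independent ones elsewhere. Apply (\ref{labels}) to the endpoints of the $J_i$. Outside an event of probability $n\Lambda(t)$, every label of $\omega$ that visits $J_i$ during $[0,t]$ stays at distance less than $b/4$ from $J_i$ throughout $[0,t]$. Such a label has the same spin and the same trajectory in $\omega^i$.
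\end{proof}

From here until the end of Section~\ref{S3} we take $\rho=\tfrac12$. The Walsh functions
\begin{equation}
\chi_S(\eta)=\prod_{x\in S}[2\eta(x)-1],\qquad S\subset\Z\text{ finite},
\end{equation}
form an orthonormal basis of $L^2(\nu_{1/2})$. The second lemma decouples in time.

\begin{lemma}\label{timemix}
Let $\tau\ge1$ and $Y\ge\sqrt\tau$. Let $A_0$ be an event with $\P(A_0)\le a$ that is determined by the active arrows in $[-Y,Y]\times[0,\tau]$, and let $A_j$ be its shift by time $j\tau$. Then, with $C$ universal,
\begin{equation}
\frac1{n^2}\sum_{j,k=0}^{n-1}\P(A_j\cap A_k)\le a^2+Ca\,\frac{Y}{\sqrt{n\tau}},\qquad n\in\N.
\end{equation}
\end{lemma}

\begin{proof}
The terms with $|j-k|\le1$ contribute at most $3a/n$. It therefore suffices to show that
\begin{equation}\label{cov}
\P(A_0\cap A_k)\le a^2+CaYu^{-1/2},\qquad k\ge2,\quad u=(k-1)\tau.
\end{equation}
Let $V$ be the set of positions at time $\tau$ of the labels that visit $[-Y,Y]$ during $[0,\tau]$. Let $V'$ be the set of positions at time $k\tau$ of those that do so during $[k\tau,(k+1)\tau]$. Then
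\[
\E|V|=\E|V'|\le2Y+1+2E\big(\max_{s\le\tau}Z_s\big)\le CY.
\]
Given the links and arrows, expand
\[
1_{A_0}=\sum_{S\subset V}g(S)\chi_S(\xi_\tau),\qquad
1_{A_k}=\sum_{S\subset V'}g'(S)\chi_S(\xi_{k\tau}).
\]
Let $\sigma$ be the permutation of $\Z$ performed by the links in $(\tau,k\tau]$. The three objects $(V,g)$, $\sigma$ and $(V',g')$ depend on links and arrows in disjoint time intervals, so they are independent. Given all links and arrows, $\xi_\tau$ has law $\nu_{1/2}$ and $\chi_{\sigma S}(\xi_{k\tau})=\chi_S(\xi_\tau)$. Hence
\[
\P(A_0\cap A_k)=\E\sum_Sg(S)\,g'(\sigma S).
\]
The term $S=\emptyset$ equals $\P(A_0)\P(A_k)$. By Cauchy--Schwarz, the other terms sum to at most
\begin{equation}\label{cs}
\Big(\E\sum_{S\ne\emptyset}g(S)^2\,1_{\{\sigma S\subset V'\}}\Big)^{1/2}
\Big(\E\sum_{S\ne\emptyset}g'(S)^2\,1_{\{\sigma^{-1}S\subset V\}}\Big)^{1/2}.
\end{equation}
For each $x$ we have $\P(\sigma x\in V')\le\E|V'|\,\max_yP(Z_u=y)\le CYu^{-1/2}$, and likewise for $\P(\sigma^{-1}x\in V)$. By Parseval, $\E\sum_Sg(S)^2=\E\sum_Sg'(S)^2=\P(A_0)$. So (\ref{cs}) is at most $CaYu^{-1/2}$, which proves (\ref{cov}).
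\end{proof}

The third lemma says that the dynamics forgets small shifts. Let $\cS_t=e^{t\cL}$, let $(\vartheta\eta)(x)=\eta(x+1)$, and take norms with respect to $\nu_{1/2}$.

\begin{lemma}\label{shift}
Let $L\ge1$, and let $f$ depend only on the sites in $[-L,L]$. Then, with $C$ universal,
\begin{equation}
\|(\cS_\tau f)\circ\vartheta-\cS_\tau f\|_2\le C\,\frac L\tau\,\|f\|_2,\qquad0<\tau\le L^2.
\end{equation}
\end{lemma}

\begin{proof}
The closed span $\mathcal H_n$ of $\{\chi_S\colon|S|=n\}$ is invariant under $\cS_\tau$ and under the shift. By orthogonality we may assume that $f\in\mathcal H_n$ with $n\ge1$ and $\|f\|_2=1$. On the coefficients $\hat g(S)$ of $g\in\mathcal H_n$, the operator $\cL$ acts as the generator of the exclusion process with $n$ particles. Thus
\[
\langle g,-\cL g\rangle=\sum_{\{S,S'\}}\big[\hat g(S)-\hat g(S')\big]^2,
\]
where the sum runs over the unordered pairs that differ by one step of one particle.

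We can go from $S$ to $S+1$ in $n$ such steps, by moving the particles one by one, starting with the rightmost. Each pair is used by at most one of these paths, because the rank of the moving particle tells which particles have already moved. By Cauchy--Schwarz,
\begin{equation}\label{paths}
\|g\circ\vartheta-g\|_2^2=\sum_S\big[\hat g(S+1)-\hat g(S)\big]^2\le n\,\langle g,-\cL g\rangle.
\end{equation}

Liggett's comparison inequality \cite[Proposition VIII.1.7]{Li} implies that, for the exclusion process started from a finite set $S$, the probability that all particles lie in a set $J$ at time $u$ is at most $\prod_{x\in S}P(x+Z_u\in J)$. Take $J=[-L,L]$ and $u=C'L^2$, with $C'\ge1$ universal and so large that each factor is at most $e^{-1}$. The $n$-particle transition kernel is symmetric and $\hat f$ is supported on subsets of $J$. Using $2\hat f(S)\hat f(S')\le\hat f(S)^2+\hat f(S')^2$, we get $\langle f,\cS_uf\rangle\le e^{-n}$.

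Let $\mu$ be the spectral measure of $-\cL$ associated with $f$, which is a probability measure on $[0,\infty)$. Since $\tau\le u$, Jensen's inequality gives $\int e^{-\lambda\tau}\mu(\di\lambda)\le e^{-n\tau/u}$. For $g=\cS_\tau f$ the right-hand side of (\ref{paths}) is therefore
\[
n\int\lambda e^{-2\lambda\tau}\mu(\di\lambda)\le\frac n\tau\,e^{-n\tau/u}\le\frac u{\tau^2}=C'\,\frac{L^2}{\tau^2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{lower}}
\label{S3}

In Section~\ref{S3.1} we derive three consequences of the assumption that $X_t$ is typically small. In Section~\ref{S3.2} we use them to compare times $t$ and roughly $2t$. In Section~\ref{S3.3} we iterate this comparison.

\subsection{Three lemmas}
\label{S3.1}

The first lemma replaces the reflection principle, which is not available because the environment is out of equilibrium at hitting times. A far excursion followed by a return is the intersection of an increasing and a decreasing event. If $X_t$ is typically small, then these two events nearly coincide, and Lemma~\ref{fkg}(a) forces their probability to be close to $0$ or to $1$. An induction over dyadic intervals excludes the second case.

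\begin{lemma}\label{maximal}
For every $a\in(0,1]$ there is a $C_a<\infty$ such that, for all $t\ge2$ and $w\ge1$,
\begin{equation}
p(t,w)\le(a/24)^2\quad\Longrightarrow\quad\P(M_t\ge C_a\,w\log t)\le a.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $w\in\N$. Put $\eps=a/24$. Let $n$ be the smallest positive integer with $\alpha t2^{-n}\le\eps$, and let $\mathcal T=\{jt2^{-n}\colon0\le j\le2^n\}$.

\medskip\noindent
{\bf 1.\ Good sites.}
Call $z\in\Z$ \emph{good} if
\begin{equation}\label{good}
\P^\pi\big(\Phi_{0,s}(z)\ge z+w\big)\le\eps,\qquad
\P^\pi\big(\Phi_{0,s}(z)\le z-w\big)\le\eps\qquad\forall\,s\in\mathcal T.
\end{equation}
This is a property of $\pi$. Let $\sigma$ be the first $s\in\mathcal T$ at which the first inequality fails, with $\sigma=\infty$ if there is none. By Lemma~\ref{fkg}(b), the event $\{\sigma=s\}$ depends only on the links up to time $s$. By Lemma~\ref{fkg}(a),
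\[
p(t,w)\ge\sum_{s\in\mathcal T}\E\Big[1_{\{\sigma=s\}}\,
\P^\pi\big(\Phi_{0,s}(z)\ge z+w\big)\,\P^\pi\big(\Phi_{s,t}(z+w)\ge z+w\big)\Big].
\]
The last factor depends only on the links after time $s$, and has mean at least $\tfrac12$. Thus $\eps^2\ge\tfrac12\eps\,\P(\sigma<\infty)$. By symmetry, $z$ fails to be good with probability at most $4\eps$.

By Markov's inequality, with probability at least $1-8\eps$ at least half of the sites $3wj$, $1\le j\le6n+2$, are good. Fix such a $\pi$, and pick good sites $z_0>z_1>\dots>z_{3n}$ among them. Put $y_i=z_i+w$ and $b=y_0+1$.

Let $r\le s$ be in $\mathcal T$ and let $1\le i\le3n$. If the walk from $(z_{i-1},0)$ is at a site $>z_{i-1}-w\ge y_i$ at time $r$ and at a site $<y_{i-1}$ at time $s$, then $\Phi_{r,s}(y_i)<y_{i-1}$ by (\ref{flow}). If it is at a site $<y_{i-1}$ at time $r$ and at a site $>z_{i-1}-w$ at time $s$, then $\Phi_{r,s}(y_{i-1})>y_i$. So (\ref{good}) gives
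\begin{equation}\label{ladder}
\P^\pi\big(\Phi_{r,s}(y_i)>y_{i-1}\big)\le2\eps,\qquad
\P^\pi\big(\Phi_{r,s}(y_{i-1})\le y_i\big)\le2\eps.
\end{equation}

\medskip\noindent
{\bf 2.\ Two inequalities.}
For $I=[r,s]$ with $r,s\in\mathcal T$, define
\[
F(I,i)=\{\exists\,u\in I\colon\Phi_{r,u}(y_i)\ge b\},\qquad
D(I,i)=\{\exists\,u\in I\colon\Phi_{u,s}(b)\le y_i\},
\]
and $h(I,i)=\P^\pi(F(I,i))$. The event $F(I,i)$ is increasing, $D(I,i)$ is decreasing, and $h(I,i)$ is non-increasing in $i$. If $I$ is split at a point of $\mathcal T$ into a first part $I_1$ and a second part $I_2$, then (\ref{flow}) and (\ref{ladder}) give
\begin{equation}\label{split}
h(I,i)\le h(I_1,i)+h(I_2,i-1)+2\eps,\qquad i\ge1.
\end{equation}
Now let $i\ge2$. By (\ref{flow}),
\[
\begin{aligned}
F(I,i)&\subset D(I,i-1)\cup\{\Phi_{r,s}(y_i)>y_{i-1}\},\\
D(I,i-1)&\subset F(I,i-2)\cup\{\Phi_{r,s}(y_{i-2})\le y_{i-1}\}.
\end{aligned}
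\]
By Lemma~\ref{fkg}(a), the events $F(I,i)$ and $D(I,i-1)$ are negatively correlated under $\P^\pi$. Together with (\ref{ladder}), this yields
\begin{equation}\label{contract}
h(I,i)\le2\eps+\P^\pi\big(F(I,i)\cap D(I,i-1)\big)\le2\eps+h(I,i)\big[h(I,i-2)+2\eps\big].
\end{equation}

\medskip\noindent
{\bf 3.\ Induction.}
We claim that $h(I,3k)\le4\eps$ for $0\le k\le n$ and every dyadic subinterval $I$ of $[0,t]$ of length $2^{k-n}t$. For $k=0$, the event $F(I,0)$ needs a right arrow at $y_0$ during $I$, which has probability at most $\eps$. Suppose that the claim holds for some $k<n$, and let $I$ have length $2^{k+1-n}t$. By (\ref{split}), $h(I,3k+1)\le10\eps$. Since $12\eps\le\tfrac12$, (\ref{contract}) then gives $h(I,3k+3)\le4\eps$. This proves the claim.

Take $k=n$. Since $y_{3n}\ge0$, the walk $X$ reaches $b$ by time $t$ with $\P^\pi$-probability at most $4\eps$. Moreover, $b\le(18n+8)w\le C_aw\log t$. Averaging over $\pi$ and using symmetry, we obtain $\P(M_t\ge C_aw\log t)\le2(8\eps+4\eps)=a$.
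\end{proof}

Put $c_0=48^{-2}$.

\begin{lemma}\label{local}
If $t\ge2$ and $p(t,\sqrt t)\le c_0$, then $\P\big(M_t\ge\sqrt t\,(\log t)^4\big)\le\Lambda(t)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{maximal} with $a=\tfrac12$, there is a $C\ge1$ such that $\P(M_t\ge r)\le\tfrac12$ for $r=\lceil C\sqrt t\log t\rceil$. Let $n=\lceil(\log t)^2\rceil$ and $J_i=[(3i-1)r,(3i+1)r]$, $1\le i\le n$. Suppose that $X$ reaches $(3n+1)r$ by time $t$. Then, by (\ref{flow}), for every $i$ the walk from $(3ir,0)$ reaches an endpoint of $J_i$ by time $t$. The latter event is determined by the active arrows in $J_i\times[0,t]$ and has probability at most $\tfrac12$. By Lemma~\ref{lateral} and symmetry,
\[
\P\big(M_t\ge(3n+1)r\big)\le2\big[2^{-n}+n\Lambda(t)\big].
\]
Finally, $(3n+1)r\le\sqrt t\,(\log t)^4$ for large $t$.
\end{proof}

The third lemma says that a displacement that is unlikely at time $t$ is very unlikely at much earlier times.

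\begin{lemma}\label{amplify}
There is a universal $C_1\ge1$ such that, for all $1\le\tau\le t$, $x>0$ and $Y\ge\sqrt\tau$,
\begin{equation}
p(t,x)\le2^{-7}\quad\Longrightarrow\quad
p(\tau,x)\le\max\big\{8\,\P(M_\tau\ge Y),\,C_1Y/\sqrt t\big\}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $x\in\N$ and that $a=p(\tau,x)>8\,\P(M_\tau\ge Y)$. Let $A_0=\{X_\tau\ge x,\,M_\tau<Y\}$, let $A_j$ be its shift by time $j\tau$, and let $n=\lfloor t/\tau\rfloor$. For $0\le j<n$, put
\[
E_j=\{X_{j\tau}\ge0\}\cap A_j\cap\{\Phi_{(j+1)\tau,t}(x)\ge x\}.
\]
By (\ref{flow}), $E_j\subset\{X_t\ge x\}$. Without the restriction on the maximum in $A_j$, Lemma~\ref{fkg}(c) would give $\P(E_j)\ge a/4$. Hence $\P(E_j)\ge a/8$. By Cauchy--Schwarz and Lemma~\ref{timemix},
\[
2^{-7}\ge\P\Big(\bigcup_jE_j\Big)\ge\frac{[\sum_j\P(E_j)]^2}{\sum_{j,k}\P(A_j\cap A_k)}
\ge\frac{2^{-6}a^2}{a^2+CaY/\sqrt{n\tau}}.
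\]
Thus $a\le CY/\sqrt{n\tau}$. Since $n\tau\ge t/2$, the claim follows.
\end{proof}

\subsection{Doubling the time}
\label{S3.2}

We measure the size of $X_t$ by the truncated second moment
\begin{equation}
q(t,R)=\E\big[(X_t/R)^2\wedge1\big].
\end{equation}
Define the universal constants $K=2^{28}C_1^2$ and $B=8\log_2(2K)+42$. Fix a time horizon $T$, and put
\begin{equation}\label{param}
\ell=\log T,\qquad\eps=\ell^{-8},\qquad\gamma=\ell^{-B},\qquad\delta=\gamma\,\ell^{-20}.
\end{equation}
In the rest of Section~\ref{S3}, $T$ is larger than a constant depending only on $\alpha$ and $\beta$. Call a pair $(t,R)$ \emph{subdiffusive} if
\begin{equation}\label{subdiff}
t\le T,\qquad1\le R\le\delta\sqrt t,\qquad q(t,R)\le\ell^{-6}.
\end{equation}
For such a pair $p(t,R)\le\tfrac12\ell^{-6}$. So, by (\ref{super}) and (\ref{param}),
\begin{equation}\label{conseq}
p(s,R)\le\ell^{-6}\quad\text{and}\quad\sqrt s\ge\ell^{20}R\qquad\text{for all }s\in[\gamma t,t].
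\end{equation}
In particular, $\gamma t\ge\ell^{40}$, and Lemma~\ref{local} applies at all times in $[\gamma t,t]$.

We first show that the motion during a time $\gamma t$ is negligible on scale $R$.

\begin{lemma}\label{gap}
If $(t,R)$ is subdiffusive, then $p(\gamma t,\eps R)\le\eps^2$.
\end{lemma}

\begin{proof}
By (\ref{conseq}) and Lemma~\ref{maximal} with $a=2^{-17}$ and $w=R$,
\[
\P(M_s\ge\sqrt s)\le\P(M_t\ge\ell^{20}R)\le2^{-17},\qquad s\in[\gamma t,t].
\]
Suppose that $K\gamma t\le s\le t$ and $p(s,x)\le2^{-7}$. Lemma~\ref{amplify}, with $\tau=s/K$ and $Y=\sqrt\tau$, gives $p(s/K,x)\le2^{-14}$. The first inequality in (\ref{super}) then gives
\[
p\Big(\frac s{2K},\frac x2\Big)\le2^{-7}.
\]
Start from $(s,x)=(t,R)$ and apply this $j=\lceil\log_2(1/\eps)\rceil$ times. This is allowed because, by the choice of $B$, the final time $s'=(2K)^{-j}t$ satisfies $s'\ge\ell^{41}\gamma t$. We obtain $p(s',\eps R)\le2^{-7}$.

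Apply Lemma~\ref{amplify} once more, at time $s'$ with $\tau=\gamma t$ and $Y=\ell^4\sqrt\tau$. Together with Lemma~\ref{local} it gives
\[
p(\gamma t,\eps R)\le\max\big\{\Lambda(\gamma t),\,C_1\ell^{4-41/2}\big\}\le\ell^{-16}.\qedhere
\]
\end{proof}

Next we show that truncated second moments of positively correlated variables are nearly superadditive. It is essential that the truncation level is multiplied by $\sqrt2$. Write $\bar x=(-1)\vee(x\wedge1)$.

\begin{lemma}\label{two}
Let $U,V$ be random variables such that $(U,V)$ and $(-U,-V)$ have the same law, $\bar U$ and $\bar V$ have the same law, and
\begin{equation}\label{pqd}
P(U>x,\,V>y)\ge P(U>x)\,P(V>y),\qquad x,y\in\R.
\end{equation}
Then, with $q=E(\bar U^2)$,
\begin{equation}
E\big[\tfrac12(U+V)^2\wedge1\big]\ge q-9q^{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $q>0$. For all $u,v\in\R$,
\begin{equation}\label{pointwise}
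(u+v)^2\wedge2\ge\bar u^2+\bar v^2+2uv\,1_{\{uv>0,\;|u|,|v|\le1/2\}}-2|\bar u\bar v|\,1_{\{uv<0\}}.
\end{equation}
This is clear when $uv\ge0$. When $uv<0$ it follows from $|\bar u+\bar v|\le|u+v|\wedge1$.

For $0<x<1$, let $G(x)=P(U>x)=P(V>x)$, so that $G(x)\le q/(2x^2)$. Put $m_r=\int_0^rG(x)\,\di x$ for $0<r\le1$. Then $m_1=\tfrac12E|\bar U|\le\tfrac12\sqrt q$ and $m_1-m_r\le q/(2r)$. By symmetry and (\ref{pqd}),
\[
E\big(|\bar U\bar V|;\,UV<0\big)=2\int_0^1\!\!\int_0^1P(U>x,\,V<-y)\,\di x\,\di y\le2m_1^2,
\]
while
\[
\begin{aligned}
E\big(UV;\,UV>0,\;|U|,|V|\le\tfrac12\big)
&\ge2\int_0^r\!\!\int_0^rP\big(x<U\le\tfrac12,\,y<V\le\tfrac12\big)\,\di x\,\di y\\
&\ge2m_r^2-4r^2G(\tfrac12)\ge2m_r^2-8r^2q.
\end{aligned}
\]
Taking expectations in (\ref{pointwise}), we get
\[
E\big[(U+V)^2\wedge2\big]\ge2q-4(m_1^2-m_r^2)-16r^2q\ge2q-2q^{3/2}/r-16r^2q.
\]
Now pick $r=q^{1/6}$.
\end{proof}

\begin{proposition}\label{double}
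If $(t,R)$ is subdiffusive, then
\begin{equation}
q\big((2+\gamma)t,\sqrt2R\big)\ge q(t,R)-C\eps.
\end{equation}
\end{proposition}

\begin{proof}
Put $\tau=\gamma t$, $k=\lceil R\rceil$ and $y=\lceil\eps R\rceil$. Lemma~\ref{gap} and (\ref{pstar}) force $\eps R>1$, so that $y\le2\eps R$. Define
\[
W=(-k)\vee(X_t\wedge k),\qquad\Delta(x)=\Phi_{t+\tau,2t+\tau}(x)-x,\qquad
\psi(x)=\frac{(x\vee0)^2}{2R^2}\wedge1.
\]
The function $\psi$ is non-decreasing and $(2/R)$-Lipschitz. By symmetry,
\begin{equation}\label{qpsi}
q\big(2t+\tau,\sqrt2R\big)=2\,\E\,\psi(X_{2t+\tau}).
\end{equation}
The grid $\Gamma=y\Z\cap[-k-y,k]$ has at most $6/\eps$ points.

\medskip\noindent
{\bf 1.\ Removing the middle interval.}
By Lemma~\ref{gap}, with probability at least $1-6\eps$ we have $\Phi_{t,t+\tau}(z)>z-y$ for all $z\in\Gamma$. In that case $\Phi_{t,t+\tau}(W)\ge W-2y$. If also $X_t\ge-k$, then $X_t\ge W$, and (\ref{flow}) gives $X_{2t+\tau}\ge W-2y+\Delta(W-2y)$. Hence
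\begin{equation}\label{step1}
\E\,\psi(X_{2t+\tau})\ge\E\big[\psi\big(W+\Delta(W-2y)\big);\,X_t\ge-k\big]-C\eps.
\end{equation}

\medskip\noindent
{\bf 2.\ Moving the second increment to the origin.}
For $a\in\Gamma$, let $f_a(\eta)=\E[\psi(a+X_t)\mid\xi_0=\eta]$. Let $\mathcal F_t$ be generated by the spins and by the links and arrows up to time $t$. By the Markov property,
\begin{equation}\label{markov}
\E\big[\psi(a+\Delta(x))\mid\mathcal F_t\big]=(\cS_\tau f_a)(\vartheta^x\xi_t),\qquad x\in\Z.
\end{equation}
Let $L=2\sqrt t\,(\log t)^4$. Resampling the spins outside $[-L,L]$ does not change $X_t$, unless $M_t\ge L/2$ or a label from outside $[-L,L]$ visits $[-L/2,L/2]$ by time $t$. By Lemma~\ref{local} and (\ref{labels}), this has probability at most $\Lambda(t)$. So $f_a$ is within $L^1$-distance $\Lambda(t)$ of its conditional expectation given the spins in $[-L,L]$. Applying Lemma~\ref{shift} to that conditional expectation, we get
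\[
\|(\cS_\tau f_a)\circ\vartheta-\cS_\tau f_a\|_1\le CL/\tau+\Lambda(t).
\]
Since $\xi_t$ has the shift-invariant law $\nu_{1/2}$, telescoping in $x$ gives
\begin{equation}\label{tele}
\E\max_{|x|\le6R}\big|(\cS_\tau f_a)(\vartheta^x\xi_t)-(\cS_\tau f_a)(\xi_t)\big|
\le C\,\frac{\delta\ell^4}\gamma+\sqrt t\,\Lambda(t)\le C\eps^2.
\end{equation}
The last inequality uses (\ref{param}) and $t\ge\ell^{40}$.

Let $W'$ be the largest point of $\Gamma$ not exceeding $W$. The variables $W$, $W'$ and $X_t$ are $\mathcal F_t$-measurable, and $|W-2y|\le6R$. Use (\ref{markov}) with $a=W'$, once with $x=W-2y$ and once with $x=0$, and sum (\ref{tele}) over $a\in\Gamma$. This gives
\[
\Big|\E\big[\psi\big(W'+\Delta(W-2y)\big)-\psi\big(W'+\Delta(0)\big);\,X_t\ge-k\big]\Big|\le C\eps.
\]
Replacing $W'$ by $W$ changes each of the two terms by at most $4\eps$. So (\ref{step1}) becomes
\begin{equation}\label{step2}
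\E\,\psi(X_{2t+\tau})\ge\E\big[\psi\big(W+\Delta(0)\big);\,X_t\ge-k\big]-C\eps.
\end{equation}

\medskip\noindent
{\bf 3.\ Positive correlations.}
On $\{X_t<-k\}$ we have $\psi(W+\Delta(0))=0$ unless $\Delta(0)>k$. By Lemma~\ref{fkg}(c),
\[
\P\big(X_t<-k,\,\Delta(0)>k\big)\le p(t,R)^2\le\eps.
\]
So the restriction $X_t\ge-k$ can be dropped from (\ref{step2}) at the cost of another $\eps$. Put $U=W/R$ and $V=\Delta(0)/R$. This pair is symmetric, it satisfies (\ref{pqd}) by Lemma~\ref{fkg}(c), and both $\bar U$ and $\bar V$ have the law of $\overline{X_t/R}$. By (\ref{qpsi}) and Lemma~\ref{two},
\[
q\big(2t+\tau,\sqrt2R\big)\ge\E\big[\tfrac12(U+V)^2\wedge1\big]-C\eps\ge q(t,R)-9\,q(t,R)^{4/3}-C\eps.
\]
Finally, $q(t,R)^{4/3}\le\ell^{-8}=\eps$.
\end{proof}

\subsection{Iteration}
\label{S3.3}

\begin{proof}[Proof of Theorem~\ref{lower}(a)]
Put
\[
t_k=(2+\gamma)^k\delta^{-2},\qquad R_k=2^{k/2},\qquad q_k=q(t_k,R_k).
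\]
Let $m$ be the largest $k$ with $t_k\le T\ell^{-24}$. Then $m\le2\ell$, and $\delta\sqrt{t_k}/R_k=(1+\gamma/2)^{k/2}\in[1,2]$ for $k\le m$.

By (\ref{pstar}), $q_0\ge2p_*>\ell^{-6}$. By (\ref{super}), the tail probabilities of $|X_{t_{k+1}}|$ are at least half those of $|X_{t_k}|$, so that always $q_{k+1}\ge\tfrac14q_k$. If $k\le m$ and $q_k\le\ell^{-6}$, then $(t_k,R_k)$ is subdiffusive, and Proposition~\ref{double} gives $q_{k+1}\ge q_k-C\eps$. Starting from the last $k\le m$ with $q_k>\ell^{-6}$, we conclude that
\begin{equation}
q_m\ge\tfrac14\ell^{-6}-Cm\eps\ge\tfrac18\ell^{-6}.
\end{equation}
Let $x=\tfrac14\ell^{-3}R_m$. Then $\sqrt T\,\ell^{-B-36}\le x\le\sqrt{t_m}$. Since $q_m\le(x/R_m)^2+2p(t_m,x)$, we have
\begin{equation}\label{weak}
p(t_m,x)\ge\tfrac1{32}\,\ell^{-6}.
\end{equation}

It remains to raise this probability to a constant. If $p(t_m,\sqrt{t_m})>c_0$, then $p(T,x)\ge\tfrac12c_0$ by (\ref{super}). Otherwise Lemma~\ref{local} applies at time $t_m$. In that case, if $p(T,x)\le2^{-7}$, then Lemma~\ref{amplify} with $\tau=t_m$ and $Y=\ell^4\sqrt{t_m}$ gives
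\[
p(t_m,x)\le\max\{\Lambda(t_m),\,C_1\ell^{-8}\},
\]
which contradicts (\ref{weak}). In both cases, therefore,
\begin{equation}\label{final}
p\big(T,\sqrt T\,(\log T)^{-B-36}\big)\ge\tfrac12c_0>10^{-4}.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}(b)]
Let $\tau=T\ell^{-4}$, $n=\lfloor\ell^4\rfloor$ and $x=\lfloor\tfrac12\sqrt\tau\,\ell^{-B-36}\rfloor$. Put
\[
A_0=\{\exists\,0\le r\le s\le\tau\colon\Phi_{r,s}(-x)\ge x\}.
\]
By considering the last visit to $-x$ before the first visit to $x$, we see that $A_0$ is determined by the active arrows in $[-x,x]\times[0,\tau]$. By (\ref{final}) at time $\tau$, $\P(A_0)\ge p(\tau,2x)\ge10^{-4}$.

Let $A_j$ be the shift of $A_0$ by time $j\tau$. If one of $A_0,\dots,A_{n-1}$ occurs, then $M_T\ge x$ by (\ref{flow}). So Chebyshev's inequality and Lemma~\ref{timemix}, with $a=\P(A_0)$ and $Y=\sqrt\tau$, give
\[
\P(M_T<x)\le Cn^{-1/2}\le C(\log T)^{-2}.
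\]
This is summable along $T=2^i$. Since $T\mapsto M_T$ is non-decreasing, the Borel--Cantelli lemma gives the claim. Both parts of the theorem hold with $\kappa=B+39$.
\end{proof}

\section{Proof of Theorems~\ref{upper} and \ref{speed}}
\label{S4}

In Section~\ref{S4.1} we show that at $\rho=\tfrac12$ the time needed to cross a strip grows faster than its width, by a power. Sections~\ref{S4.2} and \ref{S4.3} deduce the two theorems. Nothing from Section~\ref{S3} is used.

\subsection{Crossing times}
\label{S4.1}

For an interval $J=[x,y]\subset\Z$ and $s\ge0$, define
\begin{equation}
H(J,s)=\inf\big\{u\ge0\colon\Phi_{r,s+u}(x)\ge y\text{ for some }r\in[s,s+u]\big\},\qquad H_L=H([0,L],0).
\end{equation}
Thus a walk that is at $x$ at some time $\ge s$ cannot subsequently reach $y$ before time $s+H(J,s)$. By considering the last visit to $x$ before the first visit to $y$, we see that $H(J,s)\wedge u$ is determined by the active arrows in $J\times[s,s+u]$.

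The first lemma says that crossing times are superadditive. It holds for every $\rho$.

\begin{lemma}\label{add}
Let $L,n,b\in\N$ and $u\ge2$, with $b\ge\sqrt{nu}\,\log(nu)$, and put $m=u^{-1}\E_\rho(H_L\wedge u)$. Then
\begin{align}
(nu)^{-1}\,\E_\rho\big(H_{n(L+b)}\wedge nu\big)&\ge m-n\Lambda(nu),\label{addmean}\\
\P_\rho\big(H_{n(L+b)}<(m-d)nu\big)&\le e^{-2nd^2}+n\Lambda(nu),\qquad d>0.\label{addtail}
\end{align}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lateral}, with $t=nu$, to the intervals $J_i=(i-1)(L+b)+[0,L]$. Let $H^i$ denote crossing times in $\omega^i$. Put $s_0=0$ and
\[
\zeta_i=H^i(J_i,s_{i-1})\wedge u,\qquad s_i=s_{i-1}+\zeta_i,\qquad1\le i\le n.
\]
Since $s_{i-1}$ is independent of $\omega^i$, stationarity shows that the $\zeta_i$ are i.i.d.\ with the law of $H_L\wedge u$. Outside the exceptional event of Lemma~\ref{lateral}, we have $\zeta_i\le H(J_i,s_{i-1})$ for all $i$. A walk from $0$ to $n(L+b)$ crosses $J_1,\dots,J_n$ in this order. By induction, it does not reach the right endpoint of $J_i$ before time $s_i$. Hence
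\[
\P_\rho\big(H_{n(L+b)}<\zeta_1+\dots+\zeta_n\big)\le n\Lambda(nu).
\]
Take expectations to get (\ref{addmean}), and use Hoeffding's inequality to get (\ref{addtail}).
\end{proof}

At $\rho=\tfrac12$, symmetry gives a strict gain.

\begin{lemma}\label{gain}
If $\P(H_L<t)\le10^{-5}$, then $\E(H_{2L}\wedge3t)\ge2.4\,t$.
\end{lemma}

\begin{proof}
We work with $H=H([-L,L],0)$, which has the law of $H_{2L}$. Let $G$ be the event that $X$ does not reach $-L$ before time $t$, and that
\[
H\big([-L,0],jt/100\big)\ge t,\qquad H\big([0,L],jt/100\big)\ge t,\qquad0\le j\le300.
\]
By symmetry and stationarity, $\P(G^c)\le603\cdot10^{-5}<0.01$. On $G$, every left-to-right crossing of $[-L,0]$ or $[0,L]$ that starts during $[0,3t]$ lasts at least $0.99\,t$. So every left-to-right crossing of $[-L,L]$ completed by time $3t$ lasts at least $1.98\,t$. In particular, $H\ge1.98\,t$ on $G$.

Let $\sigma\in[0,\infty]$ be the time at which $X$ hits $-L$, and let $F$ be the event that $X$ does not hit $L$ before $\sigma$. By symmetry, $\P(F)\ge\tfrac12$. A walk started from $-L$ before time $\sigma$ stays weakly to the left of $X$. On $F$ it therefore does not reach $L$ before time $\sigma$, and if $\sigma<\infty$ then it is at a site $\le-L$ at time $\sigma$. It must then still make a full crossing. Since $\sigma\ge t$ on $G$, we get $H\ge2.98\,t$ on $F\cap G$. Consequently,
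\[
\E(H\wedge3t)\ge1.98\,t\,\P(G)+t\,\P(F\cap G)\ge(1.98\cdot0.99+0.49)\,t>2.4\,t.\qedhere
\]
\end{proof}

\begin{proposition}\label{cross}
Let $z=1.013$. There is a $c_1>0$ such that $\P(H_L<c_1L^z)\le10^{-5}$ for all $L\in\N$.
\end{proposition}

\begin{proof}
Let $L_0$ be a large multiple of $100$, and put
\[
L_k=20200^k\,L_0,\qquad t_k=23000^k\,L_0/(2\alpha).
\]
We claim that $\P(H_{L_k}<t_k)\le10^{-5}$ for all $k\ge0$. A crossing of $[0,L]$ uses right arrows at $0,1,\dots,L-1$ in succession, so $H_L$ dominates a sum of $L$ independent exponential variables with mean $1/\alpha$. This settles the case $k=0$.

Suppose that the claim holds for $k$. Apply Lemma~\ref{add} with
\[
L=2L_k,\qquad b=L_k/50,\qquad n=10^4,\qquad u=3t_k,\qquad d=1/30.
\]
The condition on $b$ holds for all $k$ when $L_0$ is large, because $t_k\le L_k^{3/2}/(2\alpha)$. By Lemma~\ref{gain}, $m\ge0.8$. Hence $(m-d)nu\ge t_{k+1}$, while $n(L+b)=L_{k+1}$. So (\ref{addtail}) gives
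\[
\P\big(H_{L_{k+1}}<t_{k+1}\big)\le e^{-22}+10^4\Lambda(nu)\le10^{-5},
\]
again for $L_0$ large. This proves the claim. The proposition follows because $\log23000/\log20200>z$, and because $H_L$ is positive and non-decreasing in $L$.
\end{proof}

\subsection{Upper bound at the critical density}
\label{S4.2}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $t$ be large, $L=\lceil(2t/c_1)^{1/z}\rceil$ and $n=\lceil(\log t)^2\rceil$. Then $L\ge\sqrt t\log t$, and $\P(H_L\le t)\le10^{-5}$ by Proposition~\ref{cross}. If $X$ reaches $2nL$ by time $t$, then $H([2iL,(2i+1)L],0)\le t$ for all $0\le i<n$. By Lemma~\ref{lateral} and symmetry,
\[
\P(M_t\ge2nL)\le2\big[10^{-5n}+n\Lambda(t)\big].
\]
Since $1/z<0.99$, we have $2nL\le(t-1)^{0.99}$ for large $t$. This gives the tail bound. The almost sure bound follows from the Borel--Cantelli lemma along integer $t$.
\end{proof}

\subsection{The speed near the critical density}
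\label{S4.3}

\begin{proof}[Proof of Theorem~\ref{speed}]
Put $\eps=|\rho-\tfrac12|$. The case $\eps=0$ is covered by Theorem~\ref{upper}. Since the walk jumps at total rate $\alpha+\beta$, we may assume that $\eps>0$ is small. By the symmetry $\rho\leftrightarrow1-\rho$, it suffices to bound $\limsup_{s\to\infty}X_s/s$ from above.

Let $L=\lfloor\eps^{-4/5}\rfloor$ and $t=c_1L^z$. Couple the densities $\rho$ and $\tfrac12$ by using the same links and arrows, and spins that differ at each site with probability $\eps$. The active arrows agree on $[0,L]\times[0,t]$, unless a spin in $[-L,2L]$ differs or a label from outside $[-L,2L]$ visits $[0,L]$ by time $t$. By (\ref{labels}) and Proposition~\ref{cross},
\begin{equation}\label{start}
\P_\rho(H_L<t)\le10^{-5}+(3L+1)\eps+\Lambda(t)\le\tfrac14.
\end{equation}

Now put $L_0=L$ and
\[
t_k=2^kt,\qquad b_k=\big\lceil\sqrt{t_{k+1}}\,\log t_{k+1}\big\rceil,\qquad L_{k+1}=2(L_k+b_k),\qquad
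m_k=t_k^{-1}\,\E_\rho(H_{L_k}\wedge t_k).
\]
For small $\eps$ we have $L\le2^{-k}L_k\le L+C\sqrt t\log t\le2L$ for all $k$. By (\ref{start}), $m_0\ge\tfrac34$. By (\ref{addmean}) with $n=2$, $m_{k+1}\ge m_k-\Lambda(t_{k+1})$. So, for small $\eps$, $m_k\ge\tfrac12$ for all $k$.

For large $k$ we may apply (\ref{addtail}) to $L_k$ with $n=k$, $b=L_k$, $u=t_k$ and $d=\tfrac14$. This gives
\[
\P_\rho\big(H_{2kL_k}<\tfrac14kt_k\big)\le e^{-k/8}+k\Lambda(kt_k),
\]
which is summable in $k$. Therefore $\P_\rho$-a.s., for all large $k$, we have $X_s<4k2^kL$ for all $s<\tfrac14k2^kt$. It follows that
\[
\limsup_{s\to\infty}\frac{X_s}s\le\frac{32L}t=\frac{32}{c_1}\,L^{-0.013}\le C\eps^{0.01}.\qedhere
\]
\end{proof}

\end{document}
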